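\documentclass[a4paper]{amsart}
\usepackage{amssymb, amsmath, amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem*{prob}{Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\nn}{\mathfrak{n}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Smooth solutions of polynomial equations]{Smooth solutions of polynomial equations: universality and critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a universal polynomial equation in several unknown functions, containing no derivatives. Given a smooth function $f$ on $\R^d$ and a tolerance, its finitely many real parameters can be chosen so that it has smooth solutions on $\R^{d+2}$, and so that the first unknown of \emph{every} smooth solution approximates $f$ on $\R^d$ within that tolerance. A polynomial equation can also impose an arbitrary divergent Taylor series on its smooth solutions. For every non-quasianalytic Denjoy--Carleman class, there is a polynomial equation on $\R^3$ which is solvable in that class and in no class that fails to contain it. We also give a negative answer to Thilliez's problem on smooth roots of Gevrey polynomials.
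\end{abstract}

\maketitle

\section*{Introduction}

Near a point, the smooth solutions of an analytic equation obey two classical results, due to Malgrange and Siciak for one unknown and to Artin for several.

\begin{thm}[\cite{Ma, Si}; \cite{Ar}]\label{classic}
Let $\varphi\neq0$ be a real-analytic germ at the origin of $\R^n\times\R^p$, and let $h:(\R^n,0)\to(\R^p,0)$ be a $C^\infty$ germ with $\varphi(x,h(x))=0$. If $p=1$, then $h$ is analytic. For any $p$, there are analytic solutions that agree with $h$ up to any given order at the origin.
\end{thm}

The underlying principle is that an equation which has a smooth solution has one about as regular as its coefficients. Thilliez \cite{Th2} established it for monic polynomials over quasianalytic Denjoy--Carleman rings in one variable that are stable under derivation. He asked about several variables, and about Gevrey classes. For quasianalytic equations in several variables, Belotto da Silva, Biborski and Bierstone \cite{BBB} obtained the principle with a controlled loss of regularity. Belotto da Silva and Kiro \cite{BK} recently showed that a loss can really occur. Related results are found in \cite{Th3} for powers of a function, and in \cite{To, BBK} for formal solutions of nonlinear systems. For \emph{linear} analytic systems the principle even holds globally: a smooth solution on $\R^n$ yields an analytic one, by faithful flatness and Cartan's Theorem B.

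It is natural to expect a global form of Theorem \ref{classic} for nonlinear equations, at least if one settles for solutions in a class with partitions of unity, such as a Gevrey class. We show that there is none, even for polynomial equations: the behaviour that they can impose on their smooth solutions is essentially arbitrary.

Section \ref{one} deals with one unknown. It answers the Problem at the end of \cite{Th2} in the negative, for every non-quasianalytic class (Theorem \ref{root}). That argument is elementary, and it relies on flat coefficients.

Sections \ref{formal} and \ref{several} concern polynomial equations in several unknowns. The main result is Theorem \ref{main}. It provides one polynomial with integer coefficients, depending on real parameters, with the following property. Let $f$ be smooth on $\R^d$, and let $\varepsilon$ be positive and continuous on a domain $\Omega\subset\R^d$. For suitable parameters, the equation has smooth solutions on $\R^2\times\R^d$, and the first unknown $g$ of each of them satisfies
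\[
|g(0,0,s)-f(s)|<\varepsilon(s)\quad\text{for all } s\in\Omega.
\]
Since $\varepsilon$ may be flat at $\partial\Omega$, any Taylor series can be imposed. We deduce that every non-quasianalytic class is the exact regularity threshold of a polynomial equation in three variables.

The statement is modelled on Rubel's universal differential equation \cite{Ru} and on its strengthening by Bournez and Pouly \cite{BP}, in which the initial data determine the approximating solution. Two of our devices are familiar from that subject: storing data in the digits of real parameters, and using Liouville-type numbers to outrun a given rate (see \cite{BP} and its account of Vijayaraghavan's example). A differential equation, however, carries information from one point to the next, and an equation without derivatives has no evident way of doing so. The new ingredient is a substitute for this. We store information in formal endomorphisms of a cusp singularity, whose leading terms cannot move in a smooth family. The existence of non-invertible finite endomorphisms of cusps is classical \cite{Wa, Fa}; what we need about them is proved directly.

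\section{Equations in One Unknown}\label{one}

\subsection{Weight sequences}
A \emph{weight sequence} is a sequence $M=(M_j)_{j\geq0}$ with $M_0=1$ whose ratios $\mu_j=M_{j+1}/M_j$ satisfy $1\leq\mu_0\leq\mu_1\leq\cdots$. A smooth function $u$ on an open set is \emph{of class $M$} if, on each compact subset, there is a constant $C$ with
\[
|\partial^Ju|\leq C^{j+1}j!M_j\quad\text{for all multi-indices } J,\ j=|J|.
\]
The class contains the analytic functions and is stable under products and composition. We write $\mathcal{E}_n(M)$ for its ring of germs at $0\in\R^n$. We call $M$ \emph{non-quasianalytic} if $\sum_j 1/((j+1)\mu_j)<\infty$. By the Denjoy--Carleman theorem, cut-off functions and partitions of unity of class $M$ then exist. See \cite{Th1} for background. No other condition on $M$ will be imposed.

\begin{lem}\label{smaller}
If $M$ is non-quasianalytic, there is a non-quasianalytic weight sequence $M'$ with $(M'_j/M_j)^{1/j}\to0$. Consequently, if $u$ is of class $M'$ near a compact set $K$, then
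\[
\|u\|_{K,M}:=\sup_J\sup_K\frac{|\partial^Ju|}{j!M_j}<\infty.
\]
\end{lem}

\begin{proof}
Choose $b_j$ increasing to $\infty$, with $b_0=1$ and $\sum b_j/((j+1)\mu_j)<\infty$. Define the ratios of $M'$ by $\mu'_j=\max_{i\leq j}\mu_i/b_i$. They increase and are at least $\mu_j/b_j$. Since $\mu_j$ and $b_j$ tend to $\infty$, we have $\mu'_j/\mu_j\to0$.
\end{proof}

\subsection{A counter-example}
The next proof uses a sum of disjoint bumps, as is customary for square roots since \cite{Gl}.

\begin{thm}\label{root}
Let $M$ be non-quasianalytic and let $N$ be any weight sequence. There is a function $g\geq0$ of class $M$ on $\R$ such that $\sqrt g$ is smooth, while $y^2=g(x)$ has no solution in $\mathcal{E}_1(N)$.
\end{thm}

\begin{proof}
For $k\geq1$, let $\chi_k\geq0$ be of class $M'$, supported in $(2^{-k-1},2^{-k})$, and equal to $1$ near a point $x_k$. Put
\[
h_k=\delta^k\chi_k\sqrt{(x-x_k)^2+\delta^2}.
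\]
Let $\delta\to0$ with $k$ fixed. Then $\|h_k^2\|_{[0,1],M}\to0$. The derivative of order $j\geq1$ of the square root is $O(\delta^{1-j})$, so $h_k\to0$ in $C^k$. Finally, $|h_k^{(2k+2)}(x_k)|=c_k\delta^{-k-1}$ with $c_k>0$.

Choose $\delta=\delta_k$ so that the first two norms are at most $2^{-k}$, and so that $|h_k^{(j)}(x_k)|\geq k^jj!N_j$ for $j=2k+2$. Then $h=\sum h_k$ is smooth and $g=h^2=\sum h_k^2$ is of class $M$. A continuous square root of $g$ equals $\pm h$ near each $x_k$, so it does not belong to $\mathcal{E}_1(N)$.
\end{proof}

Together with \cite[Theorem 2]{Th2}, this shows that a ring $\mathcal{E}_1(M)$ stable under derivation contains all smooth roots of its monic polynomials if and only if it is quasianalytic.

\section{Formal Solutions in Two Variables}\label{formal}

\subsection{A cusp singularity}
Let $R=\R[[x,y]]$, with maximal ideal $\mm$. In the coordinates $X=(X_1,X_2,X_3)=(z+x,z+y,z)$, put
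\[
G=X_1X_2X_3-(x^2-xy+y^2)^2,\qquad B=\R[[X]]/(G),
\]
and let $\nn$ be the maximal ideal of $B$. The associated graded ring of $B$ is $\R[X]/(X_1X_2X_3)$, which is reduced. Since $G$ is monic of degree $3$ in $z$, we have
\[
B=R\oplus Rz\oplus Rz^2,\qquad \nn^m=\mm^m\oplus\mm^{m-1}z\oplus\mm^{m-2}z^2,
\]
where $\mm^j=R$ for $j\leq0$. Let $\pi:B\to R$ be the first coordinate. The relation $G=0$ gives $\pi(z\nn^{m-1})\subset\mm^{m+1}$.

\begin{lem}\label{cusp}
\textup{(i)} The ideal $(G,\nabla G)$ of $\R[[X]]$ contains a power of the maximal ideal, and $B$ is a normal domain of dimension $2$.

\textup{(ii)} There is a convergent map $\phi=(\phi_1,\phi_2,\phi_3)$ with $\phi_i=X_i^2+O(|X|^3)$ such that $G$ divides $G\circ\phi$.
\end{lem}

\begin{proof}
Put $G_0=X_1X_2X_3-\sum X_i^4$. Call a monomial \emph{mixed} if it involves at least two variables. Suppose that $H-G_0$ is a combination of mixed quartic monomials. We claim that $H=u\cdot G_0\circ\psi$, where $u$ is a unit and $\psi$ is a formal automorphism tangent to the identity.

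A mixed term of degree $l\geq4$ has the form $X_jX_kp$ with $j\neq k$. If $i$ is the third index, the substitution $X_i\mapsto X_i-p$ removes this term and otherwise affects only degrees greater than $l$. Proceeding degree by degree, we reach $X_1X_2X_3-\sum f_i(X_i)$ with $f_i=X_i^4+\cdots$. In the coordinates $X'_i=f_i^{1/4}=X_i+\cdots$, this reads $wX_1'X_2'X_3'-\sum X_i'^4$ with $w(0)=1$. That is $w^4G_0(X'/w)$, which proves the claim.

The claim applies to $G$, so $G=u\cdot G_0\circ\psi$. At a complex critical point of $G_0$ we have $X_1X_2X_3=4X_i^4$ for each $i$, so the $|X_i|$ all equal $0$ or all equal $1/4$. Thus the origin is an isolated critical point, and (i) follows from Serre's normality criterion.

The claim also gives $H:=X_1X_2X_3-(\sum X_i^2)^2=u'\cdot G_0\circ\psi'$. Let $\Sigma(X)=(X_1^2,X_2^2,X_3^2)$. Then
\[
H\circ\Sigma=(X_1X_2X_3)^2-\Big(\sum X_i^4\Big)^2
\]
is divisible by $G_0$. Hence $\phi=\psi^{-1}\circ\psi'\circ\Sigma\circ\psi$ is a formal solution of the problem in (ii). Artin's theorem \cite{Ar}, applied to $G(\phi)=bG$, gives a convergent solution with the same $2$-jet.
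\end{proof}

We shall use normality in the following form, where $K$ is the fraction field of $B$:
\begin{equation}\label{hartogs}
\text{if } b\in K \text{ and } bI\subset B \text{ for an } \nn\text{-primary ideal } I,\text{ then } b\in B.
\end{equation}
The next lemma reflects the fact that $G$ is not quasi-homogeneous; compare \cite{Sa}.

\begin{lem}\label{deriv}
Every $\R$-derivation $\xi$ of $B$ maps $\nn^l$ into $\nn^{l+1}$ for all $l\geq1$.
\end{lem}

\begin{proof}
Lift $\xi(X_i)$ to $\xi_i\in\R[[X]]$. Then $\sum\xi_i\,\partial_iG=cG$ for some series $c$. The terms of degree $2$ give $\xi_i(0)=0$. Those of degree $3$ show that the linear part of $\xi_i$ is $\lambda_iX_i$, with $\sum\lambda_i=c(0)$. The coefficient of $X_i^4$ gives $4\lambda_i=c(0)$. Hence $c(0)=0$ and all $\lambda_i$ vanish. Thus $\xi(X_i)\in\nn^2$, and the Leibniz rule concludes the proof.
\end{proof}

\subsection{Rigidity of endomorphisms}
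Let $\End$ be the set of triples $h=(h_1,h_2,h_3)$ of elements of $\nn$ such that $G(h)=0$. We say that $h\in\End$ has \emph{level} $m\geq1$ if
\[
h_i\equiv\pm X_i^m \pmod{\nn^{m+1}},\qquad i=1,2,3.
\]
In that case
\begin{equation}\label{lead}
\pi(h_1)\equiv\pm x^m,\qquad \pi(h_2)\equiv\pm y^m\pmod{\mm^{m+1}}.
\end{equation}
We call $h$ \emph{standard} if it has a level which is a power of $2$, including $2^0$. We say that $h'\in\End$ \emph{follows} $h\in\End$ if $h'_i-h_i^2\in(h_1,h_2,h_3)^3$ for each $i$.

\begin{lem}\label{follow}
Suppose that $h'$ follows $h$. If $h$ has level $m$, then $h'$ has level $2m$. If $h'$ has level $m'$, then $h$ has level $m'/2$. In particular, $h$ is standard if and only if $h'$ is.
\end{lem}

\begin{proof}
We may assume $h\neq0$. Let $l$ be the least order of the $h_i$, and let $\bar h_i$ be their components of degree $l$ in $\R[X]/(X_1X_2X_3)$. Then $h_i'\equiv h_i^2$ modulo $\nn^{2l+1}$, which gives the first assertion.

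If $h'$ has level $m'$, then $m'=2l$ because the graded ring is reduced, and $\bar h_i^2=\pm X_i^{2l}$. On each coordinate plane, $\bar h_i$ therefore equals $\pm X_i^l$. The signs on the two planes through the $X_i$-axis agree, as one sees on that axis. So $h$ has level $l$.
\end{proof}

A path in $B$ is called \emph{smooth} if its image in each finite-dimensional space $B/\nn^l$ is smooth.

\begin{prop}\label{rigid}
Let $t\mapsto h(t)$ be a smooth path in $\End$, defined on an interval. If $h(t_0)$ has level $m$ for some $t_0$, then $h(t)\equiv h(t_0)$ modulo $\nn^{m+1}$ for all $t$.
\end{prop}

\begin{proof}
The bracket $\{f,g\}=\det(\nabla f,\nabla g,\nabla G)$ is well defined on $B$. It is a derivation in each argument, and $\{\nn^k,\nn^l\}\subset\nn^{k+l}$. For $h\in\End$ and $f\in B$, put
\begin{gather*}
\beta=(\{h_2,h_3\},\{h_3,h_1\},\{h_1,h_2\}),\qquad \gamma=(\nabla G)(h),\\
\delta(f)=(\{f,h_1\},\{f,h_2\},\{f,h_3\}).
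\end{gather*}
We have $\gamma\cdot\delta(f)=\{f,G(h)\}=0$. Taking $f=h_1,h_2,h_3$ gives $\beta\times\gamma=0$. By Lemma \ref{cusp}(i), the ideal $(\gamma)$ contains a power of $(h_1,h_2,h_3)$. In particular $\gamma\neq0$ when $h\neq0$.

Call $h$ \emph{good} if the ideal $(\beta)$ is $\nn$-primary. By Nakayama's lemma, this holds exactly when $\dim_\R B/((\beta)+\nn^{l+1})\leq l$ for some $l$. Goodness is therefore an open condition along a path.

\emph{An endomorphism of level $m$ is good.} The initial forms $\pm X_i^m$ show that $(h_1,h_2,h_3)$ is $\nn$-primary, hence so is $(\gamma)$. By \eqref{hartogs}, $\beta=u\gamma$ with $u\in B$. Now $\gamma_3\in\nn^{2m}$, while
\[
\beta_3\equiv\pm m^2X_1^mX_2^m\not\equiv0\pmod{\nn^{2m+1}}.
\]
So $u$ is a unit and $(\beta)=(\gamma)$.

\emph{If $h$ is good and $v\in B^3$ satisfies $\gamma\cdot v=0$, then $v=\xi(h)$ for a derivation $\xi$ of $B$.} Both $v$ and $\delta(f)$ are orthogonal to $\gamma$. Thus $v\times\delta(f)$ is proportional over $K$ to $\gamma$, and hence to $\beta$. Define $\xi(f)$ by
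\[
v\times\delta(f)=\xi(f)\beta.
\]
By \eqref{hartogs}, $\xi(f)\in B$, and $\xi$ is clearly a derivation. Since $\delta(h_1)=(0,\beta_3,-\beta_2)$ and $\beta\cdot v=0$, we get $v\times\delta(h_1)=v_1\beta$, that is, $\xi(h_1)=v_1$. The other two components are obtained by cyclic permutation.

Now consider the set of $t$ with $h(t)\equiv h(t_0)$ modulo $\nn^{m+1}$. It is closed. If $t_1$ belongs to it, then $h(t)$ is good on an interval $I$ around $t_1$. Differentiating $G(h(t))=0$ gives $\gamma\cdot\dot h=0$. So for each $t\in I$ we have $\dot h(t)=\xi_t(h(t))$ for some derivation $\xi_t$.

By Lemma \ref{deriv}, if $h\equiv0$ modulo $\nn^l$ throughout $I$, then $h$ is constant modulo $\nn^{l+1}$ on $I$. Apply this successively for $l=1,\ldots,m$, comparing each time with $h(t_1)$. It follows that $h$ is constant modulo $\nn^{m+1}$ on $I$. The set is therefore also open.
\end{proof}

\subsection{Counters}
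From now on, functions depend on $(x,y,s)\in\R^2\times\R^d$. We write $u^\circ(s)=u(0,0,s)$. Complex parameters and unknowns are regarded as pairs of real ones. Powers of vectors are taken componentwise.

\begin{prop}\label{counter}
Let $r\geq1$. There are polynomials $C(\zeta,x,y,W)$ and $C_0(x,y,W)$ with integer coefficients, where $\zeta\in\C^r$ and the unknowns $W$ include $\theta\in\R$ and $L\in\C^r$, with the following properties. Put $\omega=\zeta^2$.

\textup{(i)} Let $\Omega\subset\R^d$ be open and connected, and let $s_0\in\Omega$. Suppose that $W$ is a smooth solution of $C=0$ near $\{0\}\times\Omega$ which satisfies $C_0=0$ for $s=s_0$. If $s\in\Omega$ and $\theta^\circ(s)=1$, then $L^\circ(s)=\omega^{2^i}$ for some $i\in\N$.

\textup{(ii)} For each non-quasianalytic $M$, there is a solution $W=\Gamma(\zeta,x,y,\sigma)$ of $C=0$ which is of class $M$ on $\{\max_l|\zeta_l|<2\}\times\R^2\times\R$, and whose components $\theta$ and $L$ do not depend on $(x,y)$. For $\sigma=i\in\N$ it satisfies $\theta=1$ and $L=\omega^{2^i}$. For $\sigma=0$ it satisfies $C_0=0$.
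\end{prop}

We refer to this equation as a \emph{counter with seed $\omega$}.

\begin{proof}
Consider unknowns $\theta\in R$, triples $h,h'$ of elements of $\nn$, elements $e_{j\alpha}$ of $B$, and $L_l,p_l,q_l\in\C[[x,y]]$. Impose, for $1\leq i,j\leq3$ and $1\leq l\leq r$,
\begin{gather}
\theta\,G(h)=0,\qquad(1-\theta)\,G(h')=0,\label{c1}\\
\theta(1-\theta)\,(h'_i-h_i)\Big(h'_j-h_j^2-\sum_{|\alpha|=3}e_{j\alpha}h^\alpha\Big)=0,\label{c2}\\
\theta\,\big(\pi(h_2)^2-(L_l+xp_l)\,\pi(h_1)^2-(y-\zeta_lx)\,q_l\big)=0.\label{c3}
\end{gather}
Write elements of $B$ in the basis $1,z,z^2$, and elements of $\nn$ as $b_1x+b_2y+b_3z+b_4z^2$ with $b_k\in R$. Then \eqref{c1}--\eqref{c3} become finitely many polynomial equations with integer coefficients in $\zeta$, $x$, $y$ and real unknowns. Let $F$ be the sum of their squares. Let $F_0$ be the sum of the squares of $\theta-1$ and of the coordinates of $h-X$. With one more unknown $V$, put
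\[
C=(1-(x^2+y^2)V)F,\qquad C_0=(1-(x^2+y^2)V)F_0.
\]

(i) Near $x=y=0$ the first factor does not vanish, so $F=0$ there. Join $s_0$ to $s$ by a smooth path in $\Omega$, parametrized by $t\in[0,1]$. Taylor expansion in $(x,y)$ gives a smooth path of formal solutions of \eqref{c1}--\eqref{c3}. At $t=0$ we have $\theta=1$ and $h=X$.

The relatively open sets $T=\{\theta^\circ\neq0\}$ and $T'=\{\theta^\circ\neq1\}$ cover $[0,1]$. On $T$ we have $h\in\End$, and on $T'$ we have $h'\in\End$. By Proposition \ref{rigid}, the truth of ``$h$ is standard'' is locally constant on $T$, and that of ``$h'$ is standard'' is locally constant on $T'$.

On $T\cap T'$, equations \eqref{c2} show that $h'$ equals $h$ or follows $h$, because $B$ is a domain. By Lemma \ref{follow}, the two statements are equivalent there. The first holds at $t=0$, so by connectedness it holds throughout $T$.

If $\theta^\circ(s)=1$, then $h$ thus has some level $m=2^i$ at $t=1$. Substitute $y=\zeta_lx$ in \eqref{c3} and compare the coefficients of $x^{2m}$. By \eqref{lead}, $L_l^\circ(s)=\zeta_l^{2m}=\omega_l^m$.

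(ii) Put $h^{(0)}=X$ and $h^{(i+1)}=\phi(h^{(i)})$. These are elements of $\End$, with convergent coordinates by Weierstrass division. Moreover $h^{(i+1)}$ follows $h^{(i)}$, with convergent cofactors $e^{(i)}_{j\alpha}$. So $h^{(i)}$ has level $m=2^i$.

By \eqref{lead}, the restriction of $\pi(h_2^{(i)})^2/\pi(h_1^{(i)})^2$ to the line $y=\zeta_lx$ has the form $\omega_l^m+xp_l(\zeta_l,x)$. Division by $y-\zeta_lx$ then gives $q_l$ satisfying \eqref{c3} with $L_l=\omega_l^m$. Both $p_l$ and $q_l$ are holomorphic for $|\zeta_l|<2$ and $(x,y)$ in a neighbourhood of $0$ that depends only on $i$. Let $W_i$ be the solution of \eqref{c1}--\eqref{c3} consisting of these data together with
\[
\theta=1,\qquad h=h^{(i)},\qquad h'=h^{(i+1)},\qquad e=e^{(i)}.
\]

We join $W_i$ to $W_{i+1}$ by four straight segments of solutions:
\begin{enumerate}
\item move $\theta$ from $1$ to $0$;
\item move $(h,L,p,q)$ to their values in $W_{i+1}$;
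\item move $\theta$ back to $1$, which is allowed since now $h=h'$;
\item move $(h',e)$ to their values in $W_{i+1}$.
\end{enumerate}
Run through these segments as $\sigma$ goes from $i$ to $i+1$, using step functions of class $M$ that are constant near the ends of each segment. Stay at $W_0$ for $\sigma\leq0$. This solves $F=0$ for all $\zeta$ considered, with $(x,y,\sigma)$ in a fixed neighbourhood of the $\sigma$-axis.

Choose functions $\chi,\chi'$ of $(x,y,\sigma)$, of class $M$ and supported in that neighbourhood, with $\chi=1$ near the axis and $\chi'=1$ on the support of $\chi$. Multiply all unknowns except $\theta$ and $L$ by $\chi'$, and put $V=(1-\chi)/(x^2+y^2)$. Then $C=\chi F=0$ everywhere, and $C_0=\chi F_0=0$ for $\sigma=0$.
\end{proof}

\section{Equations in Several Unknowns}\label{several}

\subsection{A universal polynomial equation}

\begin{thm}\label{main}
For each $d\geq1$ there is a polynomial $P(a,x,y,s,g,Y)$ with integer coefficients, in finitely many real parameters $a$, variables $(x,y,s)\in\R^2\times\R^d$ and finitely many unknowns $(g,Y)$, with the following property.

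Let $f\in C^\infty(\R^d)$, let $\Omega\subset\R^d$ be non-empty, open and connected, and let $\varepsilon:\Omega\to(0,\infty)$ be continuous. Then there is a value of $a$ such that:
\begin{enumerate}
\item[(i)] the equation $P=0$ has a smooth solution on $\R^{d+2}$ with $g(x,y,s)=f(s)$;
\item[(ii)] every smooth solution defined near $\{0\}\times\Omega$ satisfies
\[
|g(0,0,s)-f(s)|<\varepsilon(s)\quad\text{for all } s\in\Omega.
\]
\end{enumerate}
If $M$ is non-quasianalytic, and $f$ is of class $M$ on $\R^d$ and real-analytic in $\Omega$, then $a$ can be chosen so that, in addition, the solution in \textup{(i)} is of class $M$.
\end{thm}

A first group of counters will certify that the graph of $g^\circ$ stays in a given open set. Their solutions have no limit at $\partial\Omega$, so we multiply them by a rapidly decaying factor $\lambda$. Two further counters prevent $\lambda$ from vanishing inside $\Omega$.

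\begin{proof}
\emph{Step 1: the polynomial.} Let $\T$ be the unit circle. For $L=(L^0,L^1,L^2,L^3)$ in $\C\times\C\times\C\times\C^{d+2}$ and $w\in\R^{d+2}$, put
\[
\Phi(L,w)=(\re L^1)^2-\big|(\re L^2)\,w-\re L^3\big|^2,\qquad Q(L)=\{w:\Phi(L,w)>0\}.
\]
Note that $Q(L)$ does not depend on $L^0$. If $\re L^1$ and $\re L^2$ are non-zero, it is an open ball, and every open ball arises in this way with $L\in\T^{d+5}$.

Take $d+1$ counters with a common seed $\omega\in\T^{d+5}$, and denote their distinguished unknowns by $(\theta_c,L_c)$, $0\leq c\leq d$. Take two more counters with seeds $(\eta_j,2)$, where $\eta_j\in\T$. Denote their distinguished unknowns by $(\theta'_j,(L'_j,L''_j))$, $j=0,1$. The parameter $a$ consists of square roots of the seeds and of a point $s_0\in\R^d$.

For each counter, with its own new unknown $v$, impose
\begin{equation}\label{e0}
C=0,\qquad C_0=|s-s_0|^2v.
\end{equation}
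With further unknowns $g,\lambda,\tau,\chi_c,u_c,u'_c,\kappa_j,u''_j$, impose also
\begin{gather}
\sum_c\chi_c=1,\qquad \chi_c(\theta_c-1)=0,\qquad
\chi_c^2=-u_c^2\im L_c^0=u_c'^2\,\Phi\big(L_c,(s,g,\tau)\big),\label{e1}\\
\kappa_0+\kappa_1=1,\qquad\kappa_j(\theta'_j-1)=0,\qquad \kappa_j^2=u_j''^2(\tau-\re L''_j),\label{e2}\\
\lambda=\kappa_0^2\,|L'_0-1|^2+\kappa_1^2\,|L'_1-1|^2.\label{e3}
\end{gather}
Let $U$ be the list of all unknowns other than $g$ and $\lambda$. Let $P_0(a,x,y,s,g,\lambda,U)$ be the sum of the squares of the equations \eqref{e0}--\eqref{e3}, and let $E$ be an integer greater than its degree in $U$. With $Y=(\lambda,\widetilde U,v_*)$, define
\[
P=\big(\lambda^EP_0(a,x,y,s,g,\lambda,\widetilde U/\lambda)\big)^2+\big((\lambda^2+|s-s_0|^2)\,v_*-1\big)^2.
\]
The first term is a polynomial, and it vanishes when $\lambda=0$.

Now let $f$, $\Omega$ and $\varepsilon$ be given. In the situation of the last assertion of the theorem, let $M'$ be given by Lemma \ref{smaller}, and call a function \emph{regular} if it is of class $M'$. Otherwise, let regular mean smooth. In both cases $f$ is regular on $\Omega$, and Proposition \ref{counter}(ii) provides regular solutions $\Gamma$.

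Fix $s_0\in\Omega$ and a proper regular function $\rho:\Omega\to[3,\infty)$ with $\rho(s_0)=3$. Put $w(s)=(s,f(s),\rho(s))$ and
\[
O=\{(s,g,\tau): s\in\Omega,\ |g-f(s)|<\varepsilon(s),\ |\tau-\rho(s)|<1\}.
\]
This is an open subset of $\R^{d+2}$, different from $\R^{d+2}$, and it contains every $w(s)$.

\medskip
\emph{Step 2: the choice of $\omega$.} Write $\omega=(\omega^0,\omega_*)$ with $\omega_*\in\T^{d+4}$. For each $w\in O$, the set of $L\in\T^{d+4}$ with $w\in Q(L)\subset O$ has non-empty interior. The points with dense forward orbit under squaring are dense in $\T^{d+4}$, and such an orbit visits each non-empty open set infinitely often. Choose such a point $\omega_*$ with $w(s_0)\in Q(\omega_*)\subset O$, and put
\[
Q_i=Q\big(\omega_*^{2^i}\big),\qquad S=\{i\in\N:Q_i\subset O\}.
\]
Then $0\in S$, the set $S$ is infinite, and the $Q_i$ with $i\in S$ cover $O$. The complement of $S$ is infinite too, because a point outside $O$ lies in infinitely many $Q_i$.

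Put $\omega^0=\exp\big(2\pi\sqrt{-1}\sum_{i\in S}2^{-i-1}\big)$. The binary expansion of this sum shows that
\begin{equation}\label{marker}
\im\,(\omega^0)^{2^i}<0\iff i\in S.
\end{equation}

We now solve \eqref{e1} on $\R^2\times\Omega$, with $g=f$ and $\tau=\rho$. For $i\in S$, let $\Omega_i=\{s\in\Omega:w(s)\in Q_i\}$, with the point $s_0$ removed if $i\neq0$. These open sets cover $\Omega$.

There is a locally finite cover of $\Omega$ by compact sets $K_\nu\subset\Omega_{i(\nu)}$, each with a colour $c(\nu)\in\{0,\ldots,d\}$, such that sets of the same colour are disjoint. For instance, take a sufficiently fine triangulation and the closed stars of the barycentres of its simplices in the second barycentric subdivision, coloured by the dimension of the simplex.

Choose regular functions $b_\nu,b'_\nu\geq0$ with $b_\nu>0$ on $K_\nu$ and $b'_\nu=1$ on the support of $b_\nu$. We take the supports of the $b'_\nu$ to be compact in $\Omega_{i(\nu)}$, locally finite in $\Omega$, and disjoint within each colour. Put
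\[
\sigma_c=\sum_{c(\nu)=c}i(\nu)\,b'_\nu,\qquad
\chi_c=\sum_{c(\nu)=c}b_\nu\Big/\sum_\nu b_\nu,
\]
and give the counter $c$ the value $\Gamma(\zeta,x,y,\sigma_c(s))$, where $\zeta^2=\omega$.

Since $\sigma_c=0$ near $s_0$, we can solve \eqref{e0} for a regular $v$. On the support of $b_\nu$ we have $\theta_{c(\nu)}=1$ and $L_{c(\nu)}=\omega^{2^{i(\nu)}}$. So $-\im L_c^0$ and $\Phi(L_c,w(s))$ are positive on the support of $\chi_c$. Dividing $\chi_c$ by their square roots, and extending by zero, gives regular functions $u_c$ and $u'_c$ that satisfy \eqref{e1}.

\medskip
\emph{Step 3: the choice of $\eta_0,\eta_1$, and the proof of} (i). Consider for the moment arbitrary integers $i_0=0<i_1=1<i_2<\cdots$ and arbitrary $\eta_0,\eta_1\in\T$. Put $i_{-1}=0$, $m_k=2^{i_k}$ and $T_k=2^{m_k}+1$. Then $T_0=3$ and $T_{k+1}\geq T_k+2$.

Let $H$ be a regular non-decreasing function with $H=0$ on $(-\infty,0]$ and $H=1$ on $[1,\infty)$. Define a partition of unity on $\Omega$ by
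\[
\psi_0=1-H(\rho-T_1),\qquad\psi_k=H(\rho-T_k)-H(\rho-T_{k+1})\quad(k\geq1).
\]
The function $\psi_k$ is supported in the compact set $A_k=\{T_k\leq\rho\leq T_{k+1}+1\}$. With congruences taken modulo $2$, put
\[
\kappa_j=\sum_{k\equiv j}\psi_k,\qquad
\sigma'_j=\sum_{k\equiv j,\ k\geq1}(i_k-i_{k-2})\,H(\rho-T_k+1),\qquad
u''_j=\sum_{k\equiv j}\frac{\psi_k}{\sqrt{\rho-2^{m_k}}}.
\]
Give the two remaining counters the values $\Gamma$ at $\sigma=\sigma'_j(s)$. We have $\sigma'_j=0$ near $s_0$, so \eqref{e0} can be solved as before. If $k\equiv j$, then $\sigma'_j=i_k$ on $A_k$, and there
\[
\theta'_j=1,\qquad L'_j=\eta_j^{m_k},\qquad L''_j=2^{m_k}.
\]
Thus \eqref{e2} holds. Equation \eqref{e3} holds with
\[
\lambda=\sum_k\epsilon_k\psi_k^2,\qquad \epsilon_k=|\eta_j^{m_k}-1|^2\quad(j\equiv k).
\]
We now have a regular solution $(f,\lambda,U)$ of $P_0=0$ on $\R^2\times\Omega$.

Extend the vector $Z_k=\psi_k^2\cdot(1,U)$ by zero to $\R^{d+2}$. The formulas above show that $Z_k$ \emph{depends only on $i_0,\ldots,i_{k+1}$ and on the square roots of $\eta_0,\eta_1$}. It is regular jointly in these square roots and in $(x,y,s)$.

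Let $\|\cdot\|_k$ be the norm $\|\cdot\|_{K,M}$ of Lemma \ref{smaller} for $K=\{x^2+y^2\leq k^2\}\times A_k$. If no sequence $M$ is given, use instead the $C^k$ norm on $K$. By compactness of $\T^2$, there is a number $\delta_k>0$, depending only on $i_0,\ldots,i_{k+1}$, such that
\[
\delta_k\|Z_k\|_k\leq2^{-k}\quad\text{for all }\eta_0,\eta_1\text{ and all choices of square roots}.
\]

We choose the $i_k$ by induction, together with closed arcs $I_k\subset\T$ whose interiors contain an $m_k$-th root of unity. Start with $I_0=I_1=\T$. Suppose that $i_l$ and $I_l$ are known for $l\leq k+1$, so that $\delta_k$ is known. Choose a closed arc $I_{k+2}\subset I_k$ of positive length on which
\[
0<|\eta^{m_k}-1|^2\leq\delta_k.
\]
Then choose $i_{k+2}>i_{k+1}$ so large that the interior of $I_{k+2}$ contains an $m_{k+2}$-th root of unity.

Finally take $\eta_j\in\bigcap_{k\equiv j}I_k$. This completes the choice of $a$, and $0<\epsilon_k\leq\delta_k$ for all $k$. Since $\eta_j^m\neq1$ for arbitrarily large powers $m$ of $2$, we have
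\begin{equation}\label{nonres}
\eta_j^m\neq1\quad\text{for every power } m \text{ of } 2\text{ and } j=0,1.
\end{equation}

The series $\sum\epsilon_kZ_k$ converges in $C^\infty(\R^{d+2})$. When $M$ is given, its sum is of class $M$, because each compact set lies in $\{x^2+y^2\leq k^2\}$ for all large $k$. Call the sum $(\lambda,\widetilde U)$. On $\R^2\times\Omega$ we have $\lambda>0$ and $\widetilde U=\lambda U$. Elsewhere $\lambda=0$. With $g=f$ and $v_*=1/(\lambda^2+|s-s_0|^2)$, we obtain a solution of $P=0$ on $\R^{d+2}$ with the required regularity.

\medskip
\emph{Step 4: proof of} (ii). Let $(g,\lambda,\widetilde U,v_*)$ be any smooth solution near $\{0\}\times\Omega$. The second term of $P$ forces $\lambda^\circ(s_0)\neq0$. Let $\Omega'$ be the connected component of $s_0$ in $\{s\in\Omega:\lambda^\circ(s)\neq0\}$. Near $\{0\}\times\Omega'$, the vector $U=\widetilde U/\lambda$ is smooth and \eqref{e0}--\eqref{e3} hold. So Proposition \ref{counter}(i) applies on $\Omega'$ to each counter.

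Let $s\in\Omega'$. By \eqref{e1}, there is an index $c$ with $\chi_c^\circ(s)\neq0$. Then $\theta_c^\circ(s)=1$, and so $L_c^\circ(s)=\omega^{2^i}$ for some $i$. The last equations of \eqref{e1}, together with \eqref{marker}, give $i\in S$ and
\begin{equation}\label{inO}
\big(s,g^\circ(s),\tau^\circ(s)\big)\in Q_i\subset O.
\end{equation}
It remains to show that $\Omega'=\Omega$.

By \eqref{e2}, there is an index $j$ with $\kappa_j^\circ(s)\geq1/2$. The corresponding counter then has $(L'_j,L''_j)=(\eta_j^m,2^m)$ at $(0,0,s)$, for some power $m$ of $2$. From \eqref{e2}, \eqref{inO} and \eqref{e3} we get
\[
2^m<\tau^\circ(s)<\rho(s)+1,\qquad\lambda^\circ(s)\geq\tfrac14\,|\eta_j^m-1|^2.
\]
If $s$ stays in a compact subset of $\Omega$, the first inequality leaves only finitely many possible values of $m$. By \eqref{nonres}, the second then bounds $\lambda^\circ(s)$ away from $0$. So $\Omega'$ is closed in $\Omega$. As it is also open, $\Omega'=\Omega$, and \eqref{inO} gives (ii).
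\end{proof}

\subsection{Prescribed values, Taylor series and regularity}
In the following corollaries, the equation is always $P=0$ for a suitable value of $a$. Its degree and its number of unknowns therefore depend only on $d$.

\begin{cor}\label{rubel}
Let $f$ and $\varepsilon>0$ be continuous on $\R^d$. There is a polynomial equation which has smooth solutions on $\R^{d+2}$, all of which satisfy $|g^\circ-f|<\varepsilon$ on $\R^d$.
\end{cor}

\begin{proof}
Approximate $f$ within $\varepsilon/2$ by a smooth function, and apply Theorem \ref{main} to that function with $\Omega=\R^d$ and tolerance $\varepsilon/2$.
\end{proof}

In particular, a polynomial equation can force all its smooth solutions to grow faster than a given continuous function. It can also force them to oscillate, so that none is definable in any o-minimal structure.

\begin{cor}\label{taylor}
Let $F\in\R[[s_1,\ldots,s_d]]$ be arbitrary. There is a polynomial equation which has smooth solutions on $\R^{d+2}$, and for each of them the Taylor series of $g^\circ$ at the origin is $F$.
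\end{cor}

\begin{proof}
By Borel's theorem, $F$ is the Taylor series of a smooth function $f$. Apply Theorem \ref{main} with $\Omega=\{s_1>0\}$ and $\varepsilon=e^{-1/s_1}$. For any smooth solution, $g^\circ-f$ vanishes to infinite order at $0$ along each ray in $\Omega$. Its Taylor series is therefore zero.
\end{proof}

This does not conflict with Theorem \ref{classic}. When $F$ diverges, the analytic germs provided by Artin's theorem simply do not extend to global smooth solutions.

\begin{cor}\label{critical}
Let $M$ be any non-quasianalytic weight sequence. There is a real polynomial equation on $\R^3$ such that, for every weight sequence $N$, the equation has a solution of class $N$ if and only if
\[
\sup_{j\geq1}\,(M_j/N_j)^{1/j}<\infty.
\]
In particular, for each $\sigma>1$ some polynomial equation has a solution of Gevrey order $\sigma$ and none of smaller order. Some polynomial equation has smooth solutions and no Gevrey solution at all.
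\end{cor}

\begin{proof}
We use a variant of the classical extremal function of the class. Put
\[
\Theta(t)=\sum_{k\geq0}\frac{2^{-k}M_k\,\mu_k^{-k}}{1-\sqrt{-1}\,\mu_kt},\qquad f=\re\Theta+\im\Theta.
\]
Since the ratios increase, $M_k\mu_k^{j-k}\leq M_j$ for all $j$ and $k$. Hence $|\Theta^{(j)}|\leq2\,j!M_j$ on $\R$, and $f$ is of class $M$. The series converges locally uniformly in the half-plane $\re t>0$, so $f$ is real-analytic on $(0,\infty)$. The number $\Theta^{(j)}(0)$ is $(\sqrt{-1})^j$ times a sum of positive terms. Keeping only the term $k=j$ gives
\[
|f^{(j)}(0)|\geq2^{-j}j!M_j.
\]

Apply Theorem \ref{main} with $d=1$, $\Omega=(0,\infty)$ and $\varepsilon=e^{-1/t}$. The resulting equation has a solution of class $M$. That solution is of class $N$ whenever the supremum is finite. Conversely, for any smooth solution, $g^\circ$ has the same Taylor series as $f$ at $0$. If the solution is of class $N$, then $2^{-j}M_j\leq C^{j+1}N_j$ for some constant $C$ and all $j$, so the supremum is finite.

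The last two assertions correspond to $M_j=j!^{\sigma-1}$ and $M_j=e^{j^2}$.
\end{proof}

\subsection{A question}
Our construction uses cut-off functions whenever a counter advances, so it says nothing about quasianalytic solutions. It also uses three variables: two carry the cusp, and one carries the path along which rigidity is applied. We do not settle whether either restriction is essential.

\begin{prob}
Does Corollary \ref{critical} hold for some quasianalytic class larger than the analytic one? For non-quasianalytic classes, does it hold with $\R^2$ in place of $\R^3$?
\end{prob}

\end{document}
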